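\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathscr D}
\newcommand{\PP}{\mathscr P}
\newcommand{\Sg}{\mathscr S}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\un}{\underline}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\head}[1]{\medskip\noindent{\sc #1:}}

\begin{document}

\title[Symbolic dynamics without adaptedness]{Symbolic dynamics for maps with discontinuities, without adaptedness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Billiards, non-adapted measures, symbolic dynamics.}

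\begin{abstract}
We construct finite-to-one codings by countable Markov shifts for injective maps with discontinuities, in any dimension. The coded measures need only return to some set of positive measure along hyperbolic branches; nothing is assumed on how fast orbits approach the discontinuities. This extends the theorem of Lima and Matheus. For a finite horizon Sina\u\i{} billiard, one H\"older coding captures all ergodic measures of positive entropy, adapted or not, and it follows that the measure of maximal entropy is Bernoulli for every such table. For a $C^{1+\beta}$ diffeomorphism, one continuous finite-to-one coding captures all hyperbolic measures, which answers the first part of a question of Buzzi.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Remove from the flat torus $\mathbb T^2$ finitely many disjoint convex scatterers whose boundaries are $C^3$ and positively curved, and suppose that every ray meets the interior of a scatterer. The collision map $f:M\to M$ of this table is a {\em finite horizon Sina\u\i{} billiard map}. It is hyperbolic, but grazing collisions create a set $\D$ of discontinuities near which $df$ is unbounded.

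Lima and Matheus \cite{LM} coded by a countable Markov shift the hyperbolic measures that are {\em adapted}, meaning that $\log\dist(\cdot,\D)$ is integrable. This is a real restriction: some tables have non-adapted measures of positive entropy \cite{CDLZ}, and it is not known whether the measure of maximal entropy is always adapted \cite{CD}. Our first result removes the restriction.

\begin{theorem}\label{t.billiard}
For every finite horizon Sina\u\i{} billiard map there are a topological Markov shift $(\Sigma,\sigma)$ and a H\"older continuous map $\pi:\Sigma\to M$ such that:
\begin{enumerate}[$(1)$]
\item $\pi\circ\sigma=f\circ\pi$.
\item $\pi$ is finite-to-one, and it is injective on each irreducible component.
\item $\pi[\Sigma]$ has full measure for every ergodic measure of positive entropy.
\end{enumerate}
\end{theorem}

Climenhaga and Day recently proved that $f$ has a unique measure of maximal entropy and that it is mixing \cite[Theorem A]{CD}. They left open whether it is Bernoulli. Let $h$ be its entropy.

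\begin{corollary}\label{c.mme}
For every finite horizon Sina\u\i{} billiard map, the measure of maximal entropy is Bernoulli, and
$$\liminf_{n\to\infty}e^{-hn}\,\#\{x:x\text{ has minimal period }n\}\geq1 .$$
\end{corollary}

Both conclusions were known under a sparse recurrence condition on the table \cite{BD,Buz20}. For these billiards, the corollary gives the Bernoulli property and the periodic orbit bound asked for in \cite[\S1.1]{LM}, without deciding adaptedness. It is the only statement in this paper that depends on the preprint \cite{CD}.

Theorem \ref{t.billiard} comes from a general result, Theorem \ref{t.main}, which needs some notation. Let $M$ be a second countable Riemannian manifold of dimension $d$, and let $\dist$ be the minimum of $1$ and the Riemannian distance. Let $\D\supset\partial M$ be closed, and let $f:M\setminus\D\to M$ be continuous and injective. No other regularity is assumed. Write $M_n$ for the open set of points $x$ with $x,f(x),\dots,f^n(x)\notin\D$, and $X$ for the set of points having a two-sided orbit in $M\setminus\D$. By invariance of domain, $f$ is a homeomorphism of $X$. A {\em measure} is an $f$--invariant Borel probability measure on $X$.

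Given a splitting $\R^d=\R^k\times\R^{d-k}$, write $v=(v^s,v^u)$, $|v|=\max\{\|v^s\|,\|v^u\|\}$ and $R[r]=\{v:|v|\leq r\}$.

\head{Box} A {\em box} of index $k$ is a $C^1$ embedding $\Psi:R[1]\to M\setminus\D$.

\medskip
Let $\Psi,\Psi'$ be boxes of the same index, and let $S\subset M_n\cap\Psi(R[1])$ be a compact set with $f^n(S)\subset\Psi'(R[1])$, where $n\geq1$. On $S$ we have the entry and exit coordinates $a=\Psi^{-1}$ and $b=(\Psi')^{-1}\circ f^n$. For $p,q\in S$ put $\Delta a=a(p)-a(q)$, $\Delta b=b(p)-b(q)$ and
$$\omega_j=\max\{e^{-\chi j}|\Delta a^s|,\ e^{-\chi(n-j)}|\Delta b^u|\},\qquad 0\leq j\leq n.$$

\head{Branch} $S$ is a {\em $(\kappa,\chi)$--branch} of length $n$ from $\Psi$ to $\Psi'$ if:
\begin{enumerate}
\item[(B1)] $(a^s,b^u):S\to R[1]$ is a bijection.
\item[(B2)] $|\Delta a^u|\leq\kappa\omega_0$ and $|\Delta b^s|\leq\kappa\omega_n$ for all $p,q\in S$.
\item[(B3)] $\dist(f^j(p),f^j(q))\leq\omega_j$ for all $p,q\in S$ and $0\leq j\leq n$.
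\end{enumerate}
So $S$ is a thin strip that crosses the first box in the stable direction, and its image crosses the second box in the unstable direction. In between, the strip has to miss $\D$, but it may pass arbitrarily close to it.

\head{Hyperbolic returns} Let $\chi>0$. An ergodic measure $\mu$ has {\em $\chi$--hyperbolic returns} if for every $\kappa\in(0,1)$ there are a Borel set $\Lambda$ with $\mu(\Lambda)>0$, an integer $N$, and a Borel family $(\Psi_x)_{x\in\Lambda}$ of boxes of one index with $\Psi_x(0)=x$, such that: whenever $x,f^n(x)\in\Lambda$ and $n\geq N$, the point $x$ lies in a $(\kappa,\chi)$--branch of length $n$ from $\Psi_x$ to $\Psi_{f^n(x)}$. It has {\em hyperbolic returns} if this holds for some $\chi>0$.

\begin{theorem}\label{t.main}
There are a topological Markov shift $(\Sigma,\sigma)$ and a continuous map $\pi:\Sigma\to X$ such that:
\begin{enumerate}[$(1)$]
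\item $\pi\circ\sigma=f\circ\pi$.
\item $\pi[\Sigma^\#]$ has full measure for every ergodic measure with hyperbolic returns.
\item Every point has finitely many preimages in the whole of $\Sigma$.
\item On each irreducible component, $\pi$ is injective and H\"older continuous.
\end{enumerate}
If $\chi>0$ is given and $(2)$ is only required for $\chi$--hyperbolic returns, then $\pi$ can be taken H\"older continuous on all of $\Sigma$.
\end{theorem}

Here $\Sigma^\#$ is the recurrent set, see \S\ref{s.prelim}. By ergodic decomposition, (2) extends to measures almost all of whose ergodic components have hyperbolic returns.

Call a measure {\em $\chi$--hyperbolic} if it has no Lyapunov exponent in $[-\chi,\chi]$. Under the assumptions (A1)--(A6) of \cite{LM}, every adapted ergodic $\chi$--hyperbolic measure has $\frac\chi2$--hyperbolic returns (Section \ref{s.pesin}). Hence Theorem \ref{t.main} contains the main theorem of \cite{LM}. It goes further in three ways.
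\begin{enumerate}[$\circ$]
\item It codes non-adapted measures, as Theorem \ref{t.billiard} shows. Some hypothesis must take the place of adaptedness, see Remark \ref{r.example}.
\item Fibres are finite in $\Sigma$, and not only in $\Sigma^\#$.
\item If continuity of $\pi$ suffices, the threshold $\chi$ disappears.
\end{enumerate}
The last point is of interest even when $\D=\emptyset$.

\begin{corollary}\label{c.diffeo}
Every $C^{1+\beta}$ diffeomorphism of a closed manifold has a continuous finite-to-one coding by a topological Markov shift whose image has full measure for all hyperbolic measures. The same holds for the adapted hyperbolic measures of a surface map satisfying {\rm (A1)--(A6)} of \cite{LM}.
\end{corollary}

Buzzi asked whether such a coding exists for surface diffeomorphisms, and whether it can be injective \cite[Question 3]{Buz20}. We answer the first question and leave the second open. He also showed that H\"older continuity is impossible if the exponents of the ergodic measures with positive entropy accumulate at zero.

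Some features of the earlier codings are lost. Our shift need not be locally compact, and we do not claim that a homoclinic class is coded by a single irreducible component. We treat only injective maps.

\subsection{Related literature}\label{s.lit}

\head{Non-uniformly hyperbolic maps} Sarig constructed finite-to-one codings for surface diffeomorphisms \cite{Sar}, and Ben Ovadia did so in any dimension \cite{BO18}. Discontinuities were allowed in \cite{LM}, and then by Araujo, Lima and Poletti in any dimension and for non-invertible maps \cite{ALP}. Buzzi turned such codings into injective ones \cite{Buz20}. All these works fix $\chi$, and those with discontinuities require orbits to approach $\D$ subexponentially. Boyle and Buzzi removed $\chi$ at the price of continuity \cite{BB}. Ben Ovadia coded a class of orbits that may have zero exponents, which for a particular family of diffeomorphisms covers all measures \cite{BO22}.

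\head{Billiards} Baladi and Demers constructed the measure of maximal entropy under sparse recurrence, and proved that it is then adapted and Bernoulli \cite{BD}. Lima, Obata and Poletti proved that there is at most one adapted measure of maximal entropy \cite{LOP}. Climenhaga and Day \cite{CD} work with the natural coding by a finite partition, which is not Markov. Section \ref{s.billiards} starts from a similar partition. The idea that positive entropy forces long invariant manifolds is borrowed from Buzzi's work on piecewise affine maps \cite{Buz09}.

\head{Towers and regeneration} Branches go back to Katok \cite{Kat}, and we describe them in the implicit form of Palis and Yoccoz \cite{PY}. Climenhaga, Luzzatto and Pesin lifted each hyperbolic measure of a surface diffeomorphism to a first return tower for an iterate, using domains bounded by invariant curves \cite{CLP}. We obtain first returns from a counting argument instead. It is in the spirit of Pliss times, of Pinheiro's coherent blocks \cite{Pin}, and of regeneration times for random walks \cite{SZ}.

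\subsection{Methodology}

We use neither double charts nor the Bowen--Sina\u\i{} refinement. The steps are:
\begin{enumerate}[(1)]
\item For a fixed box, regard its branches as letters. The cost of a letter counts the intermediate times at which it comes back to the middle of the box.
\item By the density theorem, each measure has a box, in a fixed countable family, for which its orbits are spelled with small average cost.
\item Two cheap spellings of one orbit must have common cuts, since each pays for the cuts of the other. This gives an injective Markov coding for each box.
\item Restrict the countably many codings by inequalities on Birkhoff averages, so that each measure survives in one of them and each point in finitely many.
\end{enumerate}

\subsection{Preliminaries}\label{s.prelim}

A {\em topological Markov shift} (TMS) is the set $\Sigma$ of two-sided paths $\un v=(v_n)_{n\in\Z}$ on a countable oriented graph, with the left shift $\sigma$ and the distance $\exp[-\min\{|n|:v_n\neq w_n\}]$. An {\em irreducible component} is the set of paths on a strongly connected component of the graph. The {\em recurrent set} $\Sigma^\#$ consists of the paths that repeat some vertex infinitely often in the future and some vertex infinitely often in the past. It carries every $\sigma$--invariant probability measure. By the Lusin--Souslin theorem, an injective continuous coding has a Borel image and a Borel inverse, so every measure carried by its image lifts to an isomorphic one.

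We fix, once and for all, constants that depend only on $d$:
\begin{equation}\label{e.const}
\lambda=(9/8)^{1/(d+1)},\qquad \delta\in(0,\tfrac14)\ \text{ with }\ \tfrac{1+2\delta}{1-2\delta}<\lambda .
\end{equation}

\section{Pesin theory}\label{s.pesin}

This section shows that the measures coded in \cite{LM} have hyperbolic returns.

\head{Pesin charts} An ergodic measure has {\em Pesin charts of rate $\chi$} if for every $\ve>0$ there are $K\geq1$, an index $k$, and the following Borel data on an invariant set of full measure:
\begin{enumerate}[$\circ$]
\item Numbers $q(x)\in(0,1]$ with $e^{-\ve}\leq q(f(x))/q(x)\leq e^\ve$.
\item $K$--Lipschitz $C^1$ embeddings $\Phi_x:R[q(x)]\to M\setminus\D$ with $\Phi_x(0)=x$.
\item Maps $f_x(v)=(A_xv^s,B_xv^u)+h_x(v)$ on $R[q(x)]$, with $\|A_x\|,\|B_x^{-1}\|\leq e^{-\chi}$, $h_x(0)=0$ and ${\rm Lip}(h_x)\leq\ve$, such that $f(\Phi_x(v))=\Phi_{f(x)}(f_x(v))$ whenever $f_x(v)\in R[q(f(x))]$.
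\end{enumerate}
Adapted $\chi$--hyperbolic measures of saddle type of a surface map satisfying (A1)--(A6) have such charts, by \cite[Lemmas 2.2, 3.1, 4.1 and Theorem 3.3]{LM}. So do the $\chi$--hyperbolic measures of a $C^{1+\beta}$ diffeomorphism of a closed manifold, by the theorem on regular neighborhoods \cite[Theorem S.3.1]{KM}, \cite[\S5.6]{BP}. As in \cite{LM}, hyperbolic measures of surface maps with discontinuities are understood to be of saddle type.

\begin{proposition}\label{p.pesin}
A measure with Pesin charts of rate $\chi$ has $\chi'$--hyperbolic returns for every $0<\chi'<\chi$.
\end{proposition}

\begin{proof}
Given $\kappa$, choose $\ve\leq\chi'$ and $N$ with
$$\theta:=(e^{-\chi}+\ve)e^{\chi'}<1,\qquad \frac{\ve e^{\chi'}}{1-e^{\chi'-\chi}}\leq\frac\kappa2,\qquad e^{(\chi'-\chi)N}\leq\frac\kappa2 .$$
Choose $s\in(0,1/K]$ such that $\Lambda=\{q>s\}$ has positive measure, and put $\Psi_x(v)=\Phi_x(sv)$. Let $x,f^n(x)\in\Lambda$ with $n\geq N$, and use the subscript $j$ for the data at $f^j(x)$. Given $(\alpha,\beta)\in R[s]$, we look for $v_j\in R[q_j]$, $0\leq j\leq n$, with $v_0^s=\alpha$, $v_n^u=\beta$ and $v_{j+1}=f_j(v_j)$. The last condition reads
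$$v_{j+1}^s=A_jv_j^s+h_j^s(v_j),\qquad v_j^u=B_j^{-1}\big(v_{j+1}^u-h_j^u(v_j)\big).$$
As $(e^{-\chi}+\ve)e^\ve<1$, the right hand sides and the boundary data define a contraction of $\prod_jR[q_j]$ into itself. So there is a unique solution. It is continuous in $(\alpha,\beta)$ and vanishes when $(\alpha,\beta)=0$.

Take two different solutions, and let $\omega_j=\max\{e^{-\chi'j}|\Delta\alpha|,e^{-\chi'(n-j)}|\Delta\beta|\}$. Since $\omega_{j\pm1}\leq e^{\chi'}\omega_j$, the number $\varrho=\max_j|\Delta v_j|/\omega_j$ satisfies $\varrho\leq\max\{1,\theta\varrho\}$. Thus $|\Delta v_j|\leq\omega_j$. Iterating $|\Delta v_j^u|\leq e^{-\chi}|\Delta v_{j+1}^u|+\ve\omega_j$ gives
$$|\Delta v_0^u|\leq e^{-\chi n}|\Delta\beta|+\ve\sum_{j=0}^{n-1}e^{-\chi j}\omega_j\leq\kappa\omega_0 .$$
In the same way, $|\Delta v_{j+1}^s|\leq e^{-\chi}|\Delta v_j^s|+\ve\omega_j$ gives $|\Delta v_n^s|\leq\kappa\omega_n$. Comparing with the zero solution, we get $v_0,v_n\in R[s]$. The points $\Phi_x(v_0)$ therefore form a $(\kappa,\chi')$--branch containing $x$, where (B3) follows from $Ks\leq1$.
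\end{proof}

Corollary \ref{c.diffeo} follows from this proposition and Theorem \ref{t.main}.

\begin{remark}\label{r.example}
Adaptedness cannot simply be erased from the main theorem of \cite{LM}. Let $f$ be a hyperbolic automorphism of $\mathbb T^2$, let $K$ be a minimal set carrying an ergodic measure $\mu$ of positive entropy, and fix $z\in K$. There are $s_i\downarrow0$ and $R_i$ such that each point within $s_i$ of $K$ enters $B(z,1/i)$ in at most $R_i$ steps. On each periodic orbit take a point $y$ farthest from $K$. If $\dist(y,K)>s_1$, select $y$. If $s_{i+1}<\dist(y,K)\leq s_i$, select the first iterate of $y$ in $B(z,1/i)$; its distance to $K$ is bounded below in terms of $i$. The closure $\D$ of the selected points meets $K$ at most in $z$, so $\mu(X)=1$. But $X$ contains no periodic orbit, while a TMS with $\Sigma^\#\neq\emptyset$ has one. So $\mu$ cannot be coded.
\end{remark}

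\section{Words and shadowing}

A {\em system} is a triple $(\Theta,\chi,\ve)$, where $\Theta$ is a box and $\chi,\ve>0$. Fix one, and let $Q=\Theta(R[1])$ and $U=\Theta(R[\frac12])$. Let $O_n$ be the open set of points $p\in M_n$ such that $p$ and $f^n(p)$ are interior to $Q$.

\head{Letters and words} A {\em letter} is a pair $(S,n)$, where $S$ is a $(\frac\delta2,\chi)$--branch of length $n$ from $\Theta$ to $\Theta$ on which $|a^u|,|b^s|\leq\frac12$. A {\em word} $w$ is a finite sequence of letters $(S_i,n_i)$, $1\leq i\leq\ell$. Its {\em cuts} are $t_i=n_1+\dots+n_i$, $0\leq i\leq \ell$, its {\em length} is $t_\ell$, and its {\em strip} is the compact set
$$S_w=\{p:f^{t_{i-1}}(p)\in S_i\text{ for }1\leq i\leq\ell\}.$$
If $p\in S_w$ and $0<i<\ell$, then $f^{t_i}(p)\in U$: the previous letter bounds the stable coordinate and the next letter bounds the unstable one.

\begin{lemma}\label{l.strip}
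Let $w$ be a word of length $n$, and let $a=\Theta^{-1}$, $b=\Theta^{-1}\circ f^n$.
\begin{enumerate}[{\rm(1)}]
\item $(a^s,b^u):S_w\to R[1]$ is a homeomorphism.
\item ${\rm diam}\,f^t(S_w)\leq\phi(t):=2\max\{e^{-\chi t},e^{-\chi(n-t)}\}$ for $0\leq t\leq n$.
\item $S_w\cap O_n$ is a connected component of $O_n$, and it is dense in $S_w$.
\end{enumerate}
In particular, two words of length $n$ whose strips share a point of $O_n$ have the same strip, and there are countably many letters.
\end{lemma}

\begin{proof}
Write $v_i=\Theta^{-1}(f^{t_i}(p))$.

(1) By (B1) and (B2), the $i$--th letter expresses $(v_i^s,v_{i-1}^u)\in R[\frac12]$ as a $\frac\delta2$--Lipschitz function of $(v_{i-1}^s,v_i^u)\in R[1]$. When $v_0^s$ and $v_\ell^u$ are prescribed, these relations are a fixed point equation for a contraction, so they have exactly one solution. A continuous bijection between compact spaces is a homeomorphism.

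(2) For two points of $S_w$ let $\varrho=\max_i|\Delta v_i|/\phi(t_i)$. The ratios for $i=0,\ell$ are at most $1$. Since $e^{-\chi|t-t'|}\phi(t')\leq\phi(t)$, condition (B2) bounds the other ratios by $\frac\delta2\varrho$. Hence $\varrho\leq1$, and (B3) gives the claim.

(3) As $|a^u|,|b^s|\leq\frac12$ on $S_w$, the homeomorphism in (1) sends $S_w\cap O_n$ onto the interior of $R[1]$. So $S_w\cap O_n$ is connected and dense in $S_w$. It is open by invariance of domain, and it is closed in $O_n$ because $S_w$ is compact.
\end{proof}

By (1), (2) and compactness, a two-sided sequence of letters with cuts $(t_i)_{i\in\Z}$, $t_0=0$, is followed by exactly one point $x$. This point lies in $X$, and $f^{t_i}(x)\in U$ for all $i$.

\head{Chains} A {\em chain} of $x\in X$ is a finite or infinite increasing sequence of integers $t_i$ such that every $f^{t_i}(x)$ is in $U$ and, for consecutive terms, $f^{t_i}(x)$ lies in a letter of length $t_{i+1}-t_i$. By Lemma \ref{l.strip}, this letter is unique.

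\head{Cost} The {\em cost} of a letter is
$$c(S,n)=\ve n+\#\{0<j<n:f^j(S)\cap U\neq\emptyset\}.$$
A word or chain is {\em forward light} if, for every $\ell$, its first $\ell$ letters cost at most $\ell/2$ in total. It is {\em backward light} if the same holds for its last $\ell$ letters. Both properties are preserved by concatenation.

\head{The set $E=E(\Theta,\chi,\ve)$} It is the set of $x\in X$ that have an infinite forward light chain starting at $0$ and an infinite backward light chain ending at $0$.

\begin{lemma}\label{l.closed}
$E$ is closed in $X$.
\end{lemma}

\begin{proof}
Let $x_m\in E$ converge to $x\in X$. The $i$--th cut of a forward light chain starting at $0$ is at most $i/(2\ve)$. Passing to a subsequence, we may assume that for each $i$ the $i$--th cut for $x_m$ equals some $t_i$ for all large $m$. Then $f^{t_i}(x)\in U$ for all $i$, so $f^{t_i}(x)\in O_n$ with $n=t_{i+1}-t_i$. For large $m$, the point $f^{t_i}(x_m)$ is in the same component of $O_n$. By Lemma \ref{l.strip}(3), the letter used by $x_m$ at $t_i$ is eventually constant and contains $f^{t_i}(x)$. So $(t_i)$ is a forward light chain of $x$. The backward chain is obtained in the same way.
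\end{proof}

\section{Coarse graining}

The goal of this section is the following statement.

\begin{theorem}\label{t.coarse}
There is a countable family $\mathscr A$ of boxes such that, for every non-periodic ergodic measure $\mu$ with $\chi$--hyperbolic returns, there are $\Theta\in\mathscr A$ and a rational $\ve>0$ with $\mu[E(\Theta,\chi,\ve)]>0$.
\end{theorem}

Put $\kappa=\delta/6$. Say that a box $\Psi$ is {\em close to} a box $\Phi$ of the same index if $\Psi(0)\in\Phi(R[\frac14])$, $\Phi(R[\frac12])\subset\Psi(R[1])$, and $\Psi^{-1}\circ\Phi-{\rm Id}$ is $\kappa$--Lipschitz on $R[\frac12]$. The boxes close to $\Phi$ form a $C^1$ neighborhood of $\Phi$. By the Lindel\"of property, there is a countable family $\mathscr A_0$ such that every box is close to one of its members.

\head{The family $\mathscr A$} It consists of the boxes $\Theta(v)=\Phi(c+rv)$ with $\Phi\in\mathscr A_0$, $c\in\Q^d$, $r\in\Q$, $r>0$ and $|c|+r\leq\frac12$.

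\begin{lemma}\label{l.change}
Let $\Theta(v)=\Phi(c+rv)$ be as above, and let $\Psi_0,\Psi_1$ be close to $\Phi$. Suppose that $x=\Psi_0(0)$ and $f^n(x)=\Psi_1(0)$ lie in $\Theta(R[\frac12])$, and that $x$ lies in a $(\kappa,\chi)$--branch $S$ of length $n$ from $\Psi_0$ to $\Psi_1$. Then $x$ lies in a $(3\kappa,\chi)$--branch $S'$ of length $n$ from $\Theta$ to $\Theta$, and
\begin{equation}\label{e.thin}
{\rm diam}\,f^j(S')\leq4r\max\{e^{-\chi j},e^{-\chi(n-j)}\},\qquad 0\leq j\leq n.
\end{equation}
\end{lemma}

\begin{proof}
Write $x=\Theta(y_0)$, $f^n(x)=\Theta(y_1)$ and
$$g_i(v):=\Psi_i^{-1}(\Theta(v))=r\,(v-y_i+e_i(v)),\qquad e_i(y_i)=0,\quad {\rm Lip}(e_i)\leq\kappa .$$
Then $|g_i|\leq2r\leq1$ on $R[1]$. On $S$ we have $(b^s,a^u)=F(a^s,b^u)$, where $F$ is $\kappa$--Lipschitz and $F(0)=0$. Let $S'$ be the set of $p\in S$ such that $p=\Theta(v)$ and $f^n(p)=\Theta(w)$ for some $v,w\in R[1]$. The pairs $(v,w)$ that occur are exactly the solutions of
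$$(w^s,v^u)=\big(y_1^s-e_1^s(w),\,y_0^u-e_0^u(v)\big)+r^{-1}F\big(g_0^s(v),g_1^u(w)\big).$$
For fixed $(v^s,w^u)\in R[1]$, the right hand side has norm at most $\frac12+4\kappa\leq1$ and is $(\kappa+\kappa^2)$--Lipschitz in $(w^s,v^u)$. This proves (B1) for $S'$.

For two points of $S'$, let $\omega_j$ and $\omega_j'$ be the weights for $S$ and $S'$, and let
$$P_0=\max\{|\Delta v|,e^{-\chi n}|\Delta w|\},\qquad P_1=\max\{e^{-\chi n}|\Delta v|,|\Delta w|\}.$$
We have $\omega_0\leq2rP_0$, hence $|\Delta v^u|\leq r^{-1}\kappa\omega_0+\kappa|\Delta v|\leq3\kappa P_0$. Likewise $|\Delta w^s|\leq3\kappa P_1$. Since $e^{-\chi n}P_1\leq P_0$, it follows that $P_0\leq\max\{\omega_0',3\kappa P_0\}$, so $P_0=\omega'_0$. Symmetrically $P_1=\omega_n'$. This is (B2) for $S'$. Finally
$$\omega_j\leq2r\max\{e^{-\chi j}\omega_0',e^{-\chi(n-j)}\omega_n'\}=2r\omega_j',$$
which gives (B3) and \eqref{e.thin}.
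\end{proof}

\begin{proof}[Proof of Theorem \ref{t.coarse}]
Take $\Lambda,N,(\Psi_x)$ for $\kappa=\delta/6$. After shrinking $\Lambda$, all the $\Psi_x$ are close to one $\Phi\in\mathscr A_0$.

\head{Choice of the box} Let $\nu$ be the pullback by $\Phi$ of the restriction of $\mu$ to $\Phi(R[1])$, and write $B(z,t)=z+R[t]$. Besicovitch's differentiation theorem holds for the balls of any norm on $\R^d$ \cite[\S\S2.8--2.9]{Fed}. So we can pick $z\in\Phi^{-1}(\Lambda)\subset R[\frac14]$, with $\Phi(z)\in X$ not periodic, such that
$$\lim_{t\to0}\frac{\nu[B(z,t)\cap\Phi^{-1}(\Lambda)]}{\nu[B(z,t)]}=1,\qquad\liminf_{t\to0}\frac{\nu[B(z,t)]}{t^d}>0 .$$
By the second property, there are arbitrarily small $t$ with $\nu[B(z,\lambda t)]\leq\lambda^{d+1}\nu[B(z,t)]$; otherwise $\nu[B(z,\lambda^{-i}t)]$ would decay at least like $\lambda^{-i(d+1)}$. As $\lambda^{d+1}=\frac98<\frac76$, for arbitrarily small $t$ we have
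$$\nu[B(z,\lambda t)]\leq\tfrac76\,\nu[B(z,t)\cap\Phi^{-1}(\Lambda)].$$
By \eqref{e.const}, for such $t$ there are rational $c,r$ with
$$B(z,t)\subset c+rR[\tfrac12-\delta],\qquad c+rR[\tfrac12+\delta]\subset B(z,\lambda t).$$
Let $\Theta(v)=\Phi(c+rv)$, $\Lambda'=\Lambda\cap\Theta(R[\frac12-\delta])$ and $V=\Theta(R[\frac12+\delta])$. Then $\mu(\Lambda')>0$ and
\begin{equation}\label{e.dense}
\mu(V\setminus\Lambda')\leq\tfrac16\mu(\Lambda').
\end{equation}
It remains to say how small $t$ is. There is $\eta>0$, depending only on $\Phi$, such that $\Phi(u+R[s])$ contains the closed ball of radius $\eta s$ about $\Phi(u)$, for all $u\in R[\frac12]$ and $0<s\leq\frac12$. Fix $T\geq N$ with $4e^{-\chi T}\leq\eta\delta$. Take $t$ so small that $\Theta\in\mathscr A$, $Q\subset M_T$ and $f^j(Q)\cap Q=\emptyset$ for $0<j\leq T$. Finally take a rational $0<\ve<\mu(\Lambda')/12$.

\head{The cost of first returns} Let $x\in\Lambda'$ have first return time $n$ to $\Lambda'$. Then $n>T\geq N$, and Lemma \ref{l.change} gives a $(\frac\delta2,\chi)$--branch $S'\ni x$. Comparing with $x$ in (B2), we get $|a^u|,|b^s|\leq(\frac12-\delta)+\delta$ on $S'$. So $(S',n)$ is a letter. Call its cost $c(x)$.

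Suppose that $f^j(S')$ meets $U$, where $0<j<n$. Since $S'$ and $f^n(S')$ lie in $Q$, we have $T<j<n-T$. By \eqref{e.thin}, $f^j(x)$ is within $\eta\delta r$ of $U$. Hence $f^j(x)\in V\setminus\Lambda'$. Kac's formula and \eqref{e.dense} now give
$$\int_{\Lambda'}c\,d\mu\leq\ve+\mu(V\setminus\Lambda')<\tfrac14\mu(\Lambda').$$
Apply the maximal ergodic inequality to $c$ and the first return map of $\Lambda'$. The points whose chain of forward returns is not forward light have measure at most $2\int_{\Lambda'}c\,d\mu<\frac12\mu(\Lambda')$. The same bound holds for backward returns. The remaining points of $\Lambda'$ have positive measure, and almost all of them belong to $E$.
\end{proof}

\section{The inverse problem}

Fix a system. An orbit may have many chains, and we need a canonical one. The next lemma is the heart of the proof.

\begin{lemma}[Splicing lemma]\label{l.splice}
Let $s<t$. Suppose that $x$ has an infinite forward light chain $\gamma$ starting at $s$, and an infinite backward light chain $\gamma'$ ending at $t$. Then $x$ has a forward light chain from $s$ to $t$, and a backward light chain from $s$ to $t$.
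\end{lemma}

\begin{proof}
A cut of one chain is a visit to $U$. If it falls strictly inside a letter of the other chain, it therefore contributes one unit to the cost of that letter.

Suppose that $\gamma$ and $\gamma'$ have no common cut in $[s,t]$. Let $g,g'\geq1$ be their numbers of cuts in $[s,t]$. The first $g$ letters of $\gamma$ reach beyond $t$, so they cost at least $g'$. Hence $g'\leq g/2$. Symmetrically $g\leq g'/2$, which is absurd.

Let $e$ be the last common cut in $[s,t]$. We claim that the chain that follows $\gamma$ on $[s,e]$ and $\gamma'$ on $[e,t]$ is forward light. This is clear if $e=t$, so assume $e<t$. Say that $\gamma$ has $\ell\geq0$ letters on $[s,e]$, of total cost $C$. Let now $g,g'$ be the numbers of cuts of $\gamma,\gamma'$ in $(e,t]$. The part of $\gamma'$ on $[e,t]$ consists of its last $g'$ letters, so its cost $C'$ satisfies
$$g\leq C'\leq g'/2 .$$
The first $\ell+g+1$ letters of $\gamma$ reach beyond $t$, so
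$$C+g'\leq(\ell+g+1)/2 .$$
Together these give $C+C'\leq\frac{\ell+1}2+\frac{g'}4-g'+\frac{g'}2\leq\frac{\ell+1}2$. Thus every initial segment of the new chain with more than $\ell$ letters has average cost at most $\frac12$. The shorter ones are initial segments of $\gamma$. This proves the claim.

Symmetrically, switching at the first common cut gives a backward light chain.
\end{proof}

\head{Blocks} A {\em block} is a pair $(S,n)$ such that $S$ is the strip of some forward light word of length $n$, and also the strip of some backward light word of length $n$. It is {\em prime} if there are no blocks $(S_1,n_1),(S_2,n_2)$ with $n=n_1+n_2$ and $S=S_1\cap f^{-n_1}(S_2)$.

\medskip
The two chains given by Lemma \ref{l.splice} have strips that contain $f^s(x)\in O_{t-s}$. By Lemma \ref{l.strip} the strips coincide. Therefore:
\begin{equation}\label{e.block}
\text{if $s<t$ and $f^s(x),f^t(x)\in E$, then $f^s(x)$ lies in a unique block of length $t-s$.}
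\end{equation}

\head{The shift $\Sigma_E$} Its vertices are the pairs $(B,i)$, where $B=(S,n)$ is a prime block and $0\leq i<n$. The edges are $(B,i)\to(B,i+1)$ for $i<n-1$, and $(B,n-1)\to(B',0)$ for all prime $B'$. A path $\un v$ is a two-sided sequence of prime blocks laid along $\Z$. Let $\pi_E(\un v)\in X$ be the unique point that follows these blocks. Clearly $\Sigma_E$ is irreducible and $\pi_E\circ\sigma=f\circ\pi_E$.

\begin{theorem}\label{t.inverse}
The map $\pi_E$ has the following properties.
\begin{enumerate}[{\rm(1)}]
\item If $v_i=w_i$ for $|i|\leq n$, then $\dist(\pi_E(\un v),\pi_E(\un w))\leq2e^{-\chi n}$.
\item $\pi_E(\un v)\in E$ if and only if $v_0$ has the form $(B,0)$.
\item $\pi_E$ is injective. Its image is the set of points that visit $E$ infinitely often in the past and in the future.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) This is Lemma \ref{l.strip}(2).

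(2) Let $x=\pi_E(\un v)$, and let $s$ be a time at which a block starts. Spell the later blocks with forward light words and the earlier blocks with backward light words. This shows that $f^s(x)\in E$. Now suppose that a block $(S,n)$ occupies $[s,s+n]$, and that $f^t(x)\in E$ for some $s<t<s+n$. By \eqref{e.block}, $x$ follows blocks $S_1$ on $[s,t]$ and $S_2$ on $[t,s+n]$. Then $S_1\cap f^{-(t-s)}(S_2)$ and $S$ are strips of words of length $n$, and both contain $f^s(x)\in O_n$. So they are equal, contradicting that $(S,n)$ is prime.

(3) By (2) and \eqref{e.block}, the point $\pi_E(\un v)$ determines the times at which blocks start, and then the blocks themselves. So $\pi_E$ is injective, and its image lies in the stated set. Conversely, let $x$ be in this set, and let $s<t$ be consecutive visits to $E$. The block given by \eqref{e.block} is prime. Otherwise it splits at some time $e\in(s,t)$, and $f^e(x)\in U$. A forward light word for the second piece, followed by a forward light chain starting at $t$, is a forward light chain starting at $e$. In the same way there is an infinite backward light chain ending at $e$. Then $f^e(x)\in E$, a contradiction. So $x$ follows a sequence of prime blocks.
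\end{proof}

\section{Symbolic dynamics}

We now have countably many injective codings, but a point may be coded by infinitely many of them. We cut them down using Birkhoff averages.

\subsection{Restricting a TMS}

Call a function on a TMS {\em local} if it is bounded and depends on finitely many coordinates. Write ${\rm Av}_ng=\frac1n\sum_{i=0}^{n-1}g\circ\sigma^i$. The next lemma is the ladder decomposition of a random walk.

\begin{lemma}\label{l.ladder}
Let $g$ be a local function on a TMS $\Sigma$. There are a TMS $\Sigma'$ and an injective map $\iota:\Sigma'\to\Sigma$, induced by a map between the vertex sets, such that:
\begin{enumerate}[{\rm(1)}]
\item $\liminf_{n\to\infty}{\rm Av}_ng\geq0$ at every point of $\iota[\Sigma']$.
\item $\iota[\Sigma']$ carries every ergodic $\nu$ with $\int g\,d\nu>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a higher block recoding, $g$ depends only on $v_0$. Put $G(s,t)=\sum_{s\leq i<t}g(v_i)$, and call $s$ a {\em ladder time} of $\un v$ if $G(s,t)\geq0$ for all $t>s$. Call a finite path $(v_0,\dots,v_{n-1})$ a {\em run} if $G(0,t)\geq0$ for $0<t\leq n$, and for each $0<s<n$ there is $t\in(s,n]$ with $G(s,t)<0$.

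In a two-sided concatenation of runs, the ladder times are exactly the starting times of the runs. Conversely, the path between consecutive ladder times $s'<t'$ is a run. Indeed, if $s'<s<t'$ then $G(s,t)<0$ for some $t>s$, and if $t>t'$ then also $G(s,t')=G(s,t)-G(t',t)<0$.

Let the vertices of $\Sigma'$ be the pairs formed by a run and a position in it. An edge advances one position, or goes from the last position of a run to the first position of any run that may follow it in $\Sigma$. Reading the current vertex of $\Sigma$ defines $\iota$. By the previous paragraph, $\iota$ is a bijection onto the set of paths whose ladder times are unbounded in both directions. This gives (1). If $\int g\,d\nu>0$, then $G(0,t)\to+\infty$ almost surely, and a time where $G(0,\cdot)$ attains its minimum is a ladder time. Poincar\'e recurrence then gives (2).
\end{proof}

\subsection{A finite-to-one Markov extension}

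\begin{proof}[Proof of Theorem \ref{t.main}]
Enumerate the systems $(\Theta,\chi,\ve)$ with $\Theta\in\mathscr A$ and $\chi,\ve$ rational. For the last assertion of the theorem, use only the given $\chi$ instead. Let $E_j,\Sigma_j,\pi_j$, $j\geq1$, be the corresponding sets and codings, and put $F_j=E_1\cup\dots\cup E_{j-1}$.

Fix $j$. For $L\geq1$ and $\un v\in\Sigma_j$, let $\psi_L(\un v)=1$ if there is $\un w\in\pi_j^{-1}(F_j)$ with $w_i=v_i$ for $|i|\leq L$, and let $\psi_L(\un v)=0$ otherwise. By Lemma \ref{l.closed} and the continuity of $\pi_j$, the functions $\psi_L$ decrease to $\mathbf 1_{F_j}\circ\pi_j$. Define
$$g_L=\mathbf 1_{E_j}\circ\pi_j-j\,\psi_L-\tfrac1L .$$
This is a local function, by Theorem \ref{t.inverse}(2). Also $g_1\leq0$, and $g_{L'}-g_L\geq\frac1L-\frac1{L'}$ for $L'\geq L$.

For $L\geq2$, apply Lemma \ref{l.ladder} to $g_L$, and then apply it on the resulting TMS to $\frac1L-g_{L-1}$. We obtain a TMS $\Sigma_{j,L}$ that injects into $\Sigma_j$. On its image,
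\begin{equation}\label{e.av}
\liminf_{n\to\infty}{\rm Av}_ng_L\geq0,\qquad\limsup_{n\to\infty}{\rm Av}_ng_{L-1}\leq\tfrac1L .
\end{equation}
The image carries every ergodic $\nu$ with $\int g_L\,d\nu>0$ and $\int g_{L-1}\,d\nu<\frac1L$.

Let $\Sigma$ be the disjoint union of all the $\Sigma_{j,L}$ and of one cycle for each periodic orbit in $X$ whose points are isolated fixed points of some iterate of $f$. There are countably many such orbits. Define $\pi$ on $\Sigma_{j,L}$ by composing the injection with $\pi_j$, and on the cycles in the obvious way. Part (1) is clear. The pieces of $\Sigma$ are open, and each irreducible component lies in one of them. So Theorem \ref{t.inverse} gives continuity and part (4). When $\chi$ is fixed, the bound in Theorem \ref{t.inverse}(1) is the same on all pieces, hence $\pi$ is H\"older continuous.

\head{Proof of {\rm(2)}} Let $\mu$ be ergodic with hyperbolic returns. Suppose first that it is carried by a periodic orbit. Then some point $x$ of this orbit lies in a branch $S$ of some length $n$ from $\Psi_x$ to itself, with $f^n(x)=x$. By invariance of domain, $S$ is a neighborhood of $x$. If $p\in S$ is fixed by $f^n$, then $a(p)=b(p)$, and (B2) gives $|a(p)|\leq\kappa|a(p)|$, so $p=x$. Hence $\mu$ is coded by one of the cycles.

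Suppose now that $\mu$ is not periodic. Decreasing $\chi$ preserves the property of $\chi$--hyperbolic returns. So by Theorem \ref{t.coarse} there is a least $j$ with $\mu(E_j)>0$, and then $\mu(F_j)=0$. By Theorem \ref{t.inverse}(3), $\mu$ lifts to an ergodic measure $\nu$ on $\Sigma_j$. We have $\int g_L\,d\nu\uparrow\mu(E_j)>0$. Let $L$ be least with $\int g_L\,d\nu>0$. Then $L\geq2$ and $\int g_{L-1}\,d\nu\leq0$. So $\nu$ lifts to $\Sigma_{j,L}$, and the lift is carried by $\Sigma^\#$.

\head{Proof of {\rm(3)}} Since $\pi$ is injective on each piece and at most one cycle codes a given point, it suffices to show that a point $x$ lies in finitely many of the sets $\pi[\Sigma_{j,L}]$. If $x\in\pi[\Sigma_{j,L}]$, the first inequality in \eqref{e.av} shows that its forward orbit visits $E_j$ with lower density at least $1/L$, and visits $F_j$ with upper density at most $1/j$.

Fix one such pair $(j,L)$. If also $x\in\pi[\Sigma_{j',L'}]$ with $j'>j$, then $E_j\subset F_{j'}$, so $1/L\leq1/j'$. Thus only finitely many first indices occur.

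Finally, suppose that $x\in\pi[\Sigma_{j,L}]\cap\pi[\Sigma_{j,L'}]$ with $L'>L$. Both preimages map to the same point of $\Sigma_j$, because $\pi_j$ is injective. At this point, \eqref{e.av} gives
$$\tfrac1{L'}\geq\limsup{\rm Av}_ng_{L'-1}\geq\liminf{\rm Av}_ng_L+\tfrac1L-\tfrac1{L'-1}\geq\tfrac1L-\tfrac1{L'-1}.$$
So $L'\leq2L+1$. Thus each first index occurs with finitely many second indices.
\end{proof}

\section{Dispersing billiards}\label{s.billiards}

Let $f$ be a finite horizon Sina\u\i{} billiard map. The phase space is a finite union of cylinders, with coordinates $r$ (arclength) and $\vf\in[-\frac\pi2,\frac\pi2]$. Put $\Sg_0=\{|\vf|=\frac\pi2\}$, $\Sg_{\pm1}=\Sg_0\cup f^{\mp1}(\Sg_0)$ and $\D=\Sg_1\cup\Sg_{-1}$. Then $X$ is the set of orbits without grazing collisions. Only countably many orbits graze twice, so by Poincar\'e recurrence every ergodic measure of positive entropy is carried by $X$.

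Let $\mathcal K_{\min},\mathcal K_{\max}$ be the extreme curvatures of the scatterers, and $\tau_{\min}$ the shortest free flight. Define
$$\mathcal C^u=\{\mathcal K_{\min}\leq d\vf/dr\leq\mathcal K_{\max}+\tau_{\min}^{-1}\},\qquad\chi_0=\log(1+2\mathcal K_{\min}\tau_{\min}),$$
and let $\mathcal C^s$ be the image of $\mathcal C^u$ under $d\vf\mapsto-d\vf$. A piecewise $C^1$ curve is {\em increasing} (resp.\ {\em decreasing}) if $r$ and $\vf$ are monotone along it in the same (resp.\ opposite) sense. It is {\em unstable} (resp.\ {\em stable}) if it is moreover tangent to $\mathcal C^u$ (resp.\ $\mathcal C^s$). The letter $C$ denotes constants that depend only on the table.

We use the following standard facts, and their time reversed versions; see \cite[Chapters 2 and 4]{CM}.
\begin{enumerate}
\item[(S1)] Off $\Sg_1$ the map $f$ is $C^1$, all entries of $df$ are negative, and $df$ sends $\{dr\,d\vf\geq0\}$ into $\mathcal C^u$. For $v\in\mathcal C^u$ we have $\|df^nv\|\geq C^{-1}e^{\chi_0n}\|v\|$.
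\item[(S2)] At $x\in X$, the nested cones $df^n(\mathcal C^u)$ shrink to a line, spanned by a unit vector $e^u(x)$. Similarly the cones $df^{-n}(\mathcal C^s)$ define $e^s(x)$.
\item[(S3)] (Continuation of singularities.) $\Sg_1\setminus\Sg_0$ is covered by finitely many curves contained in $\Sg_1$. Each of them lifts to the universal cover as the graph $r=\gamma(\vf)$, $|\vf|\leq\frac\pi2$, of a continuous decreasing function.
\item[(S4)] If $W$ is connected and misses $\Sg_1$, then ${\rm diam}\,f(W)\leq C({\rm diam}\,W)^{1/2}$.
\end{enumerate}

\subsection{A finite partition}

Cut $M$ into finitely many small half-open coordinate rectangles, called {\em cells}, and fix a lift of each one. Differences and coordinates of points in one cell are computed in this lift. We take the cells so small that, by (S4), the image under $f^{\pm1}$ of a connected subset of a cell that misses $\Sg_{\pm1}$ has diameter much smaller than the perimeter of any scatterer.

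\head{The partition $\PP$} Two points of $M\setminus\D$ are in the same element of $\PP$ if they are in the same cell, and on the same side of every lift of every curve in (S3) and in its time reversed version. This partition is finite. A connected subset of a cell that misses $\D$ lies in one element. We say that $p,q$ {\em agree on} $J\subset\Z$ if $\PP(f^j(p))=\PP(f^j(q))$ for all $j\in J$.

\begin{lemma}\label{l.order}
Let $p,q$ agree on $[0,n]$, and let $W$ be an increasing curve from $p$ to $q$ in their cell. For $0\leq j\leq n$, the set $f^j(W)$ is an increasing curve in the cell of $f^j(p)$, and it misses $\Sg_1$. For $j\geq1$ it is unstable and misses $\Sg_{-1}$. The time reversed statement holds for decreasing curves.
\end{lemma}

\begin{proof}
Say that $p\leq q$ in both coordinates. If $p,q$ are to the right of a decreasing graph, then so is every $z\geq p$. If they are to the left of it, then so is every $z\leq q$. By (S3), the rectangle spanned by $p$ and $q$ misses $\Sg_1$, hence so does $W$. Then $f(W)$ is an unstable curve that misses $\Sg_{-1}$. If $n\geq1$, it joins two points of one cell, and it is too small to wind around the cylinder. Being monotone, it stays in the rectangle spanned by its endpoints. Now use induction.
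\end{proof}

\begin{lemma}\label{l.companion}
Let $p\neq q$ in $X$ agree on $[0,\infty)$. For every $n$ there is a curve $W$ from $p$ to $q$ such that, for $0\leq j\leq n$, the curve $f^j(W)$ is stable, lies in $\PP(f^j(p))$, and has length at most $Ce^{-\chi_0j}$. In particular $q-p\in\mathcal C^s$. The time reversed statement holds for points that agree on $(-\infty,0]$.
\end{lemma}

\begin{proof}
Suppose that the segment from $f^{n+1}(p)$ to $f^{n+1}(q)$ is increasing. By Lemma \ref{l.order}, all its images are monotone curves inside cells, so they have bounded length. This contradicts (S1). Hence the segment is decreasing. Let $W$ be its image under $f^{-n-1}$. By Lemma \ref{l.order}, for $0\leq j\leq n$ the curve $f^j(W)$ is stable, lies in a cell and misses $\D$. The length bound follows from (S1), since $W$ has bounded length.
\end{proof}

As $\mathcal C^s\cap\mathcal C^u=\{0\}$, the partition $\PP$ separates the points of $X$ under iteration. So it is a generator for every measure.

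\subsection{Positive entropy gives hyperbolic returns}

\begin{proposition}\label{p.billiard}
Every ergodic measure of positive entropy has $\chi$--hyperbolic returns, for all $0<\chi<\chi_0$.
\end{proposition}

\begin{proof}
Fix such a measure $\mu$, and fix $\kappa\in(0,1)$. We discard invariant null sets without comment.

\head{Step 1. Conditional measures} Let $\xi^u(x)$ and $\xi^s(x)$ be the sets of points of $X$ that agree with $x$ on $(-\infty,0]$ and on $[0,\infty)$ respectively. Let $\mu^u_x,\mu^s_x$ be the conditional measures. Since $\PP$ is a finite generator, Birkhoff's theorem applied to the conditional information function gives
$$-\tfrac1n\log\mu_x^u\{y:y\text{ agrees with }x\text{ on }[1,n]\}\longrightarrow h_\mu(f)>0\quad\text{a.e.}$$
So $\mu_x^u$ has no atoms, and likewise $\mu_x^s$. By Lemma \ref{l.companion}, the coordinate $r$ is injective on $\xi^u(x)$ and on $\xi^s(x)$. For a non-atomic measure on a line, almost every point has positive mass on each side. So there is $\eta>0$ for which the set $G$ of points $x$ satisfying the four inequalities
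$$\mu_x^{s/u}\{y:\pm(r(y)-r(x))>\eta\}>\eta$$
has positive measure.

\head{Step 2. The set $\Lambda$} The partitions $f^{-n}\xi^u$ increase to the partition into points. By the martingale convergence theorem,
$$\mu^u_{f^n(x)}[f^n(G)]=\mu(G\,|\,f^{-n}\xi^u)(x)\longrightarrow1\quad\text{for a.e. }x\in G.$$
Using Egorov's theorem, (S2) and continuity, choose $\Lambda\subset G$ of positive measure, an integer $N_0$ and $\rho_0>0$ such that for all $x\in\Lambda$:
\begin{enumerate}[(i)]
\item $\mu^u_{f^n(x)}[f^n(G)]>1-\eta$ for $n\geq N_0$.
\item The ball $B(x,\rho_0)$ misses $\D$, and $f^{\pm N_0}$ are $C^1$ on it. At each of its points, written in the basis $e^s(x),e^u(x)$, the cone $df^{-N_0}(\mathcal C^s)$ lies in $\{|v^u|\leq\frac\kappa2|v^s|\}$ and the cone $df^{N_0}(\mathcal C^u)$ lies in $\{|v^s|\leq\frac\kappa2|v^u|\}$.
\end{enumerate}
For $x\in\Lambda$ define
$$\Psi_x(v)=x+\rho\,\big(v^se^s(x)+v^ue^u(x)\big).$$
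Below, $\rho$ is small and $N\geq N_0$ is large, in terms of the table and of $\eta,\rho_0,\kappa,\chi$ only. Let $x,f^n(x)\in\Lambda$ with $n\geq N$. We extend the coordinates $a=\Psi_x^{-1}$ and $b=\Psi_{f^n(x)}^{-1}\circ f^n$ beyond the boxes by using the same affine formulas.

\head{Step 3. Two stable walls} Since $f^n(x)\in G$, property (i) gives points $y^+,y^-\in G$ that agree with $x$ on $(-\infty,n]$, and such that the numbers $r(f^n(y^\pm))-r(f^n(x))$ have opposite signs and modulus greater than $\eta$. By Lemma \ref{l.companion}, $f^j(y^\pm)-f^j(x)\in\mathcal C^u$ for $0\leq j\leq n$, and $\dist(y^\pm,x)\leq Ce^{-\chi_0n}$. By Lemma \ref{l.order} and the sign of $df$, each iterate reverses the order of $x$ and $y^\pm$. So $y^+$ and $y^-$ are also on opposite sides of $x$ at time $0$. Label them so that $y^-<x<y^+$ in both coordinates.

Since $y^\pm\in G$, Lemma \ref{l.companion} gives a stable curve $W^\pm$ through $y^\pm$ that extends by at least $\eta$ in the $r$ coordinate on each side of $y^\pm$. All its points agree with $x$ on $[0,n]$, and $f^n(W^\pm)$ has length at most $Ce^{-\chi_0n}$.

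\head{Step 4. The strip} The cones $\mathcal C^s$ and $\mathcal C^u$ are uniformly transverse. Hence, for $|\alpha|<2$, the line $\{a^s=\alpha\}$ meets each of $W^\pm$ at exactly one point, which depends continuously on $\alpha$. Let $I_\alpha$ be the segment between these two points. It is parallel to $e^u(x)$. Also $x\in I_0$, because $y^-<x<y^+$ and $W^\pm$ are decreasing.

By Lemma \ref{l.order}, $f^n$ is $C^1$ near $I_\alpha$, and $f^n(I_\alpha)$ is an unstable curve. Its endpoints are within $Ce^{-\chi_0n}$ of $f^n(y^\pm)$. So $b^u$ is strictly monotone on $I_\alpha$, and at the two endpoints it has opposite signs and modulus at least $\rho^{-1}(C^{-1}\eta-Ce^{-\chi_0n})>1$.

Let $\Omega$ be the union of the segments $I_\alpha$ without their endpoints, which is an open set. The map $(a^s,b^u)$ is injective on $\Omega$, and its image contains $R[1]$. Its derivative is invertible, because $df^ne^u(x)\in\mathcal C^u$ is not parallel to $e^s(f^n(x))$. Let $p(\alpha,\beta)$ be its $C^1$ inverse, and let $S=p(R[1])$. Then $x=p(0,0)\in S$.

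\head{Step 5. Estimates} The vector $\partial_\beta p$ is parallel to $e^u(x)$, and $db^u(\partial_\beta p)=1$. The vector $df^n\partial_\alpha p$ is parallel to $e^s(f^n(x))$, and $da^s(\partial_\alpha p)=1$. By transversality and (S1),
\begin{equation}\label{e.der}
\|df^j\partial_\alpha p\|\leq C\rho e^{-\chi_0j},\qquad\|df^j\partial_\beta p\|\leq C\rho e^{-\chi_0(n-j)},\qquad0\leq j\leq n .
\end{equation}
Integrating along segments of $R[1]$ gives (B3), since $\rho$ is small. It also gives $S\subset B(x,\rho_0)$ and $f^n(S)\subset B(f^n(x),\rho_0)$. With Lemma \ref{l.order}, this shows that $S\subset M_n$. By (ii) and \eqref{e.der}, as functions of $(\alpha,\beta)$,
$$|\partial_\alpha a^u|,\ |\partial_\beta b^s|\leq\tfrac\kappa2,\qquad|\partial_\beta a^u|,\ |\partial_\alpha b^s|\leq Ce^{-\chi_0n}\leq\tfrac\kappa2e^{-\chi n}.$$
This gives (B2). Comparing with $x$, we get $|a^u|,|b^s|\leq\kappa$, so $S$ and $f^n(S)$ lie in their boxes. Condition (B1) holds by construction. Thus $S$ is a $(\kappa,\chi)$--branch.
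\end{proof}

\begin{proof}[Proof of Theorem \ref{t.billiard}]
Apply Theorem \ref{t.main} with $\chi=\chi_0/2$, and use Proposition \ref{p.billiard}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.mme}]
By \cite[Theorem A]{CD}, $f$ has a mixing measure of maximal entropy $\mu$, with entropy $h\in(0,\infty)$. By Proposition \ref{p.billiard} and Theorems \ref{t.coarse} and \ref{t.inverse}, $\mu$ is isomorphic to a measure $\nu$ on an irreducible TMS $\Sigma_E$ that is coded injectively into $X$. Injectivity also shows that no measure on $\Sigma_E$ has entropy greater than $h$.

By Gurevi\v c \cite{Gur69,Gur70}, a measure of maximal entropy on an irreducible TMS of finite entropy $h$ is a Markov chain, whose transition probabilities have the form $e^{-h}\rho_w/\rho_v$ on the edges $v\to w$. The chain $\nu$ is mixing, hence Bernoulli \cite{Orn}.

Let $Z_n(v)$ be the number of closed paths of length $n$ based at $v$. The probability of being back at $v$ after $n$ steps is $e^{-hn}Z_n(v)$. It is at most $1$, and it converges to $\nu\{v_0=v\}$ because the chain is mixing. At most $ne^{hn/2}$ of these paths have minimal period less than $n$. Since $\pi_E$ is injective, it preserves minimal periods. So the lower limit in the statement is at least $\nu\{v_0\in F\}$ for every finite set $F$ of vertices, and hence it is at least $1$.
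\end{proof}

\end{document}
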